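\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title[Negative directions of Kobayashi curvature]{Negative directions of Kobayashi curvature for ample bundles on projective manifolds}
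\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
On every polarized projective manifold of dimension $n\ge2$ and in
every rank $r\ge n$, we construct a slope-stable ample vector bundle
on which each smooth strongly pseudoconvex Finsler metric has, at
some point, Kobayashi curvature with $n-1$ negative eigenvalues.
This number is optimal. The bundles are Galois conjugate to
Griffiths-positive bundles, so neither Griffiths nor Kobayashi
positivity has a purely algebraic characterization. For $n\ge10$,
semipositivity also fails in rank $n-1$. In rank two on any surface,
$c_2/c_1^2$ can be taken arbitrarily close to $1/2$, and we prove
that this constant is sharp on $\PP^2$ and $\PP^1\times\PP^1$.
The examples give maximal failure of the Hartshorne--Schneider
conjecture, and they disprove the converse of the Andreotti--Grauert
theorem on $N$-folds for every $1\le q\le N-2$.
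\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be a holomorphic vector bundle on a connected complex
projective manifold, and let $\PP(E)$ be its bundle of lines.
One calls $E$ ample if $\OO_{\PP(E^*)}(1)$ is ample. Griffiths
\cite{Griffiths} asked whether every ample bundle carries a
Griffiths-positive Hermitian metric. Kobayashi \cite{Kobayashi}
showed that ampleness of $E$ amounts to the existence of a negatively
curved Finsler metric on $E^*$. He then raised the following weaker
form of Griffiths' question.

\begin{problem}[Kobayashi]\label{prob:kobayashi}
Does every ample vector bundle admit a smooth strongly pseudoconvex
Finsler metric with positive Kobayashi curvature?
\end{problem}

Both questions have affirmative answers on curves \cite{Umemura,CF},
and both were recently answered negatively on particular surfaces.
Du--Xie \cite{DX} found an ample rank-two bundle on an abelian
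surface with no Griffiths-semipositive metric. The preprint
\cite{OAI} gives explicit ample rank-two bundles on
$\PP^1\times\PP^1$ with no Griffiths-positive metric. The closest
result to ours is due to Liu--Wan \cite[Theorem~1.1]{LW}. On each
Hirzebruch surface they construct an ample rank-two bundle, stable
for a specified polarization and with $c_2/c_1^2=13/16$, such that
the Kobayashi curvature of every metric has a negative eigenvalue
somewhere.

The examples of \cite{DX,LW} are deformations of a sum of two
indefinite line bundles. They require Picard number at least two and
an irreducibility theorem for sheaves on the given surface. We remove
all restrictions on the base and the polarization, and we obtain the
largest possible number of negative eigenvalues. If $\sigma$ is a
field automorphism of $\C$ fixing a field of definition of $X$, we
write $E^\sigma$ for the conjugate of a bundle $E$ on $X$. It is
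again an algebraic vector bundle on $X$.

\begin{theorem}\label{thm:main}
Let $X$ be a projective manifold of dimension $n\ge2$, let $P$ be an
ample divisor, and let $r\ge n$. There is an ample $\mu_P$-stable
vector bundle $E$ of rank $r$ on $X$ with the following properties.
\begin{enumerate}
\item\label{item:index}
For every smooth strongly pseudoconvex Finsler metric on $E$, there
is a nonzero vector at which the Kobayashi curvature has at least
$n-1$ negative eigenvalues.
\item\label{item:singular}
A plurisubharmonic function on $E^*$ that is a seminorm on each
fibre vanishes identically.
\item\label{item:galois}
There is an automorphism $\sigma$ of $\C$, fixing a field of
definition of $X$, such that $E^\sigma$ is Griffiths positive.
\end{enumerate}
If $n=r=2$ and $\eta>0$, one can also require
$c_2(E)<(\frac12+\eta)c_1(E)^2$.
\end{theorem}

Hence Problem~\ref{prob:kobayashi} has an affirmative answer on a
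given projective manifold only in dimension at most one. On every
projective surface, including $\PP^2$, it fails in every rank
$r\ge2$. The number $n-1$ cannot be increased. A Hermitian--Einstein
metric on a stable ample bundle \cite{UY} has positive mean
curvature, so its curvature has a positive eigenvalue at every
nonzero vector. Metrics of positive mean curvature exist on all
ample bundles \cite{LZZ}.

Assertion~(\ref{item:singular}) excludes singular semipositive
Hermitian metrics as well. Assertion~(\ref{item:galois}) shows that
the two questions cannot be repaired by an algebraic equivalent of
positivity. No condition invariant under $\operatorname{Aut}(\C)$
characterizes the existence of a positive or semipositive metric,
whether Hermitian or Finsler. This is compatible with the first-jet
criterion of \cite{DXjet}, which involves Hermitian matrices.

The bound on Chern numbers in Theorem~\ref{thm:main} is also optimal.
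Below it, Griffiths' question has an affirmative answer on the plane
and on the quadric.

\begin{theorem}\label{thm:threshold}
Every ample rank-two vector bundle $E$ on $\PP^2$ or
$\PP^1\times\PP^1$ with $c_2(E)<\frac12c_1(E)^2$ admits a
Griffiths-positive Hermitian metric.
\end{theorem}

The same inequality appears in the ampleness criterion of
Schneider--Tancredi \cite{ST} and in Pingali's work on the vector
bundle Monge--Amp\`ere equation \cite{Pingali}.

We next consider ranks below the dimension. Products give examples
in every dimension $n\ge2$ and every rank $r\ge2$; see
Section~\ref{sec:applications}. On an arbitrary base of large
dimension we can lower the rank by one.

\begin{theorem}\label{thm:corank}
Let $X$ be a projective manifold of dimension $n\ge10$, and let $P$
be an ample divisor. There is an ample $\mu_P$-stable vector bundle
of rank $n-1$ on $X$ that has no smooth strongly pseudoconvex
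Finsler metric with semipositive Kobayashi curvature.
\end{theorem}

\begin{remark}\label{rem:range}
An ample sum of line bundles is Griffiths positive, so a
counterexample cannot split. To our knowledge, no nonsplit bundle of
rank at most $n-2$ on $\PP^n_\C$ is known for $n\ge6$, and
Hartshorne \cite{Hartshorne} conjectures that there is none of rank
two for $n\ge7$. For $n\ge10$, any extension of the range $r\ge n-1$
on all bases would therefore produce such a bundle. We leave open,
on an arbitrary base, the ranks $2\le r\le n-2$, and the rank $n-1$
for $3\le n\le9$.
\end{remark}

The same bundles bear on two questions about partial positivity; the
definitions are in Section~\ref{sec:preliminaries}. The first is
stated in \cite[Conjecture~4.1]{Demailly99}, and the second comes
from \cite{DPS}.

\begin{conjecture}[Hartshorne--Schneider]\label{conj:HS}
In a projective manifold, the complement of a submanifold of
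codimension $r$ with ample normal bundle is $r$-convex.
\end{conjecture}

\begin{problem}[Demailly--Peternell--Schneider]\label{prob:DPS}
Is every $q$-ample line bundle on a projective manifold of
dimension $N$ also $q$-positive?
\end{problem}

Liu--Wan \cite[Theorem~1.2]{LW} disproved Conjecture~\ref{conj:HS}
with Hirzebruch surfaces in fourfolds. A negative answer to
Problem~\ref{prob:DPS} for $(N,q)=(3,1)$ can be deduced from their
example. That problem has an affirmative answer for $q=0$ and, by
Yang \cite{Yang}, for $q=N-1$. Ottem \cite[Theorem~10.3]{Ottem} gave
counterexamples for $N/2-1<q<N-2$.

\begin{theorem}\label{thm:applications}
\leavevmode
\begin{enumerate}
\item\label{item:HS}
Let $X$ be a projective manifold of dimension $n\ge2$, and let
$r\ge n$. Then $X$ embeds in a projective $(n+r)$-fold $Z$, with
ample normal bundle, so that $Z\setminus X$ is $(n+r-1)$-convex but
not $(n+r-2)$-convex.
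\item\label{item:AG}
For all $N\ge3$ and $1\le q\le N-2$, there is a smooth rational
projective $N$-fold with a $q$-ample line bundle that is not
$q'$-positive for any $q'<\min(2q,N-1)$. In particular, it is not
$q$-positive.
\end{enumerate}
\end{theorem}

Thus Problem~\ref{prob:DPS} is now decided for every pair $(N,q)$.

Our general plan is that of Du--Xie \cite{DX}, also followed in
\cite{LW}: an obstruction that is open in the classical topology
must meet a dense ample locus. We replace their integral
obstructions by a maximum principle. An arbitrary Finsler metric is
compared with the maximum of finitely many Hermitian metrics, a
function of the kind studied in the theory of $q$-convexity with
corners \cite{DF}. This comparison detects the number of negative
directions, and it can be made on a branched cover of the base.

The indefinite line bundles then need to exist only on the cover.
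They come from a Schwarzenberger bundle \cite{Schwarzenberger},
which is a special member of a linear family of Steiner bundles
whose general member is Griffiths positive. Steiner bundles serve as
ample comparison bundles in \cite{DX}. A fixed twist is made small
by a pullback of high degree, as in \cite{OAI}. For
Theorem~\ref{thm:corank}, we place a Steiner bundle inside the
restriction of a Tango bundle \cite{Tango} to a plane.

Section~\ref{sec:preliminaries} collects the definitions, and
Section~\ref{sec:analytic} develops the obstruction.
Theorems~\ref{thm:main} and~\ref{thm:corank} are proved in
Sections~\ref{sec:steiner} and~\ref{sec:tango}.
Section~\ref{sec:threshold} proves Theorem~\ref{thm:threshold}, and
Section~\ref{sec:applications} proves Theorem~\ref{thm:applications}.

\section{Preliminaries}\label{sec:preliminaries}

We describe Kobayashi curvature through Levi forms, following
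\cite{Kobayashi} and \cite[\S2]{LW}. Positive normalizing constants
play no role and are omitted.

\subsection{Finsler metrics and their curvature}

Let $E\to X$ have rank $r$, and let $E^\circ$ be the complement of
the zero section. Tangent vectors are of type $(1,0)$, and
$\LL_\rho$ denotes the Levi form of a real function $\rho$. A
\emph{squared Finsler metric} is a smooth positive function $G$ on
$E^\circ$ with $G(\lambda v)=|\lambda|^2G(v)$. It is \emph{strongly
pseudoconvex} if $\LL_G$ is positive definite on every vertical
tangent space $\mathcal V_v$. In that case let $\mathcal H_v$ be the
$\LL_G$-orthogonal complement of $\mathcal V_v$. Euler's identity
gives a Levi-orthogonal decomposition
\begin{equation}\label{eq:splitting}
 \ker\partial G(v)=\mathcal H_v\oplus\mathcal V'_v,
 \qquad \mathcal V'_v=\mathcal V_v\cap\ker\partial G(v),
 \qquad \dim\mathcal V'_v=r-1.
\end{equation}
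The \emph{Kobayashi curvature} at $v\in E_x\setminus\{0\}$ is the
Hermitian form on $T_xX$ given by
\[
 \KK_G(v)(u)=-\LL_G(u^{\mathcal H})/G(v),
\]
where $u^{\mathcal H}\in\mathcal H_v$ is the lift of $u$.

For a Hermitian metric $h$ with Chern curvature $\Theta_h$, this
becomes
\[
 \KK_h(v)(u)=h(\Theta_h(u,\bar u)v,v)/|v|_h^2.
\]
The dual metric satisfies $\KK_{h^*}(\xi)=-\KK_h(v)$ for
$\xi=h(\cdot,v)$. Hence $h$ is Griffiths positive exactly when
$|\cdot|^2_{h^*}$ is strictly plurisubharmonic on $(E^*)^\circ$.

\subsection{Partial positivity and stability}

Let $M$ be a complex manifold of dimension $N$. It is
\emph{$q$-convex} if some smooth exhaustion has at least $N-q+1$
positive Levi eigenvalues off a compact set. Suppose that $M$ is
projective. A line bundle $L$ is \emph{$q$-positive} if it has a
smooth metric whose curvature has at least $N-q$ positive eigenvalues
everywhere. It is \emph{$q$-ample} if, for each coherent sheaf
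$\mathcal F$, one has $H^i(M,\mathcal F\otimes L^m)=0$ for $i>q$ and
$m\gg0$. For a bundle $E\to X$, we put
\[
 U_E=\PP(\OO_X\oplus E)\setminus\PP(\OO_X).
\]
This is the union of $E^\circ$ and the divisor at infinity.

Stability always means slope-stability, with
$\mu_P(\mathcal F)=c_1(\mathcal F)\cdot P^{n-1}/\operatorname{rk}\mathcal F$.
Stability and ampleness are Zariski-open in algebraic families of
vector bundles; see \cite[Proposition~2.3.1 and \S3.A]{HL} and
\cite[Theorem~1.2.17]{Lazarsfeld}.

\section{A pointwise obstruction from finitely many metrics}
\label{sec:analytic}

This section introduces the obstruction, shows that it survives
small deformations, and derives its consequences for Finsler
metrics, exhaustions, and dual seminorms.

\subsection{Barriers and their persistence}

Let $W$ be a nonzero holomorphic vector bundle on a compact complex
manifold $Y$, and let $p\ge1$. A \emph{$p$-barrier} on $W$ is a
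finite family of smooth Hermitian metrics $h_1,\ldots,h_l$ such that
$\KK_{h_j}(w)$ has at least $p$ negative eigenvalues whenever
\[
 |w|_{h_j}=\max_i|w|_{h_i}>0.
\]
We call a bundle $E$ on a compact complex manifold $X$
\emph{$p$-obstructed} if there are a holomorphic map $g:Y\to X$ from
a compact complex manifold and a surjection of holomorphic bundles
$\theta:g^*E\to W$ such that $W$ has a $p$-barrier.

\begin{lemma}\label{lem:open}
A $p$-barrier for $(W,\bar\partial)$ is also a $p$-barrier for every
integrable operator $\bar\partial+A$ with $\|A\|_{C^1}$ sufficiently
small.
\end{lemma}

\begin{proof}
The Chern connection of $h_j$ changes by $A-A^{*h_j}$, so its
curvature changes by a uniformly small amount. The set of pairs
$(j,w)$ with $|w|_{h_j}=\max_i|w|_{h_i}=1$ is compact and does not
depend on $A$. Having at least $p$ negative eigenvalues is an open
condition.
\end{proof}

\begin{lemma}\label{lem:filtration}
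Suppose that $W$ has a filtration by holomorphic subbundles whose
successive quotients are line bundles $L_1,\ldots,L_l$. If each $L_j$
has a metric whose curvature $R_j$ has at least $p$ negative
eigenvalues everywhere, then $W$ has a $p$-barrier.
\end{lemma}

\begin{proof}
Assume first that $W=\bigoplus_jL_j$. For $\delta>0$, put
\[
 |w|^2_{h_j}=|w_j|^2+\delta\sum_i|w_i|^2.
\]
These metrics have the same Chern connection, and
\[
 |w|^2_{h_j}\,\KK_{h_j}(w)=|w_j|^2R_j+\delta\sum_i|w_i|^2R_i.
\]
If $|w|_{h_j}$ is the largest of the norms, then $|w_i|\le|w_j|$ for
all $i$. The right-hand side is then $|w_j|^2(R_j+O(\delta))$,
uniformly on $Y$. For small $\delta$ we obtain a $p$-barrier.

In general, split the filtration smoothly. The Dolbeault operator of
$W$ becomes triangular, and its diagonal part is the split operator.
Conjugation by constant diagonal matrices makes the off-diagonal part
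arbitrarily small in $C^1$ without changing the isomorphism class.
Lemma~\ref{lem:open} completes the proof.
\end{proof}

\subsection{The comparison principle}

\begin{proposition}\label{prop:comparison}
Let $E\to X$ be $p$-obstructed of rank $r$, and let
$\hat g:g^*E\to E$ be the natural map. Let $\rho$ be a smooth real
function on $E^\circ$, and let $c$ be a regular value of
$\rho\circ\hat g$. Suppose that the union $K$ of $\{\rho\le c\}$ and
the zero section is a compact neighbourhood of the zero section.
Then there are $v\in\rho^{-1}(c)$ and subspaces
\[
 N_0=\mathcal V_v\cap\ker\partial\rho(v)\ \subset\ N\ \subset\
 \ker\partial\rho(v)
\]
of dimensions $r-1$ and $r+p-1$, such that $\LL_\rho\ge0$ on $N$ and
$\LL_\rho>0$ on $N\setminus N_0$.
\end{proposition}

\begin{proof}
Put $\tilde\rho=\rho\circ\hat g$ and
$\varphi_i=|\theta(\cdot)|^2_{h_i}$.

\textbf{The point of contact.}
The set $\hat g^{-1}(K)$ is a compact neighbourhood of the zero
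section of $g^*E$. Choose an index $j$ and a point $\tilde v$ of this
set for which $\varphi_j(\tilde v)$ is as large as possible. Then
$w=\theta(\tilde v)$ satisfies $|w|_{h_j}=\max_i|w|_{h_i}>0$. The
radial derivative of $\varphi_j$ at $\tilde v$ is positive. Hence
$\tilde\rho(\tilde v)=c$, and $d\varphi_j=\lambda\,d\tilde\rho$ at
$\tilde v$ for some $\lambda>0$.

The function $\varphi_j-\lambda\tilde\rho$ has a critical point at
$\tilde v$, and its restriction to the smooth hypersurface
$\{\tilde\rho=c\}$ has a maximum there. Its real Hessian is therefore
nonpositive on the tangent space of this hypersurface. It follows that
\begin{equation}\label{eq:comparison}
 \lambda\LL_{\tilde\rho}\ge\LL_{\varphi_j}
 \quad\text{on }\ker\partial\tilde\rho(\tilde v)
 =\ker\partial\varphi_j(\tilde v).
\end{equation}

\textbf{The positive directions.}
Apply \eqref{eq:splitting} to $(W,h_j)$ at $w$. By the definition of
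a barrier, the Levi form of $|\cdot|^2_{h_j}$ is positive definite on
a $p$-dimensional subspace $A\subset\mathcal H_w$, and hence on
$A\oplus\mathcal V'_w$. The map $\theta$ is a submersion of total
spaces. Put
\[
 \tilde N=(d\theta)^{-1}(A\oplus\mathcal V'_w),\qquad
 \tilde N_0=(d\theta)^{-1}(\mathcal V'_w).
\]
These subspaces of $\ker\partial\varphi_j(\tilde v)$ have dimensions
$r+p-1$ and $r-1$, and $\tilde N_0$ is the vertical part of that
kernel. By \eqref{eq:comparison}, $\LL_{\tilde\rho}$ is nonnegative
on $\tilde N$ and positive on $\tilde N\setminus\tilde N_0$.

\textbf{Descent to $E$.}
We have $\LL_{\tilde\rho}(a)=\LL_\rho(d\hat g(a))$, so $d\hat g$
kills no vector of $\tilde N\setminus\tilde N_0$. It is also an
isomorphism on vertical spaces. Thus it is injective on $\tilde N$,
even where $g$ is ramified. Take $v=\hat g(\tilde v)$ and
$N=d\hat g(\tilde N)$.
\end{proof}

\begin{corollary}\label{cor:obstruction}
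Let $E$ be a $p$-obstructed bundle of rank $r$ on a compact $n$-fold.
\begin{enumerate}
\item For every strongly pseudoconvex squared Finsler metric $G$,
some $\KK_G(v)$ has at least $p$ negative eigenvalues.
\item If $\OO_{\PP(E)}(-1)$ is $q$-positive, then $q\ge r+p-1$.
\item If $U_E$ is $q$-convex, then $q\ge r+p$.
\end{enumerate}
\end{corollary}

\begin{proof}
For any squared Finsler metric $G$, homogeneity shows that
Proposition~\ref{prop:comparison} applies with $\rho=G$ and $c=1$.
If $G$ is strongly pseudoconvex, then \eqref{eq:splitting} gives
$N=(N\cap\mathcal H_v)\oplus N_0$. The first summand has dimension
$p$, and $\LL_G$ is positive definite on it. This proves (1).

A metric on $\OO_{\PP(E)}(-1)$ is a squared Finsler metric $G$, not
necessarily pseudoconvex. The space $\ker\partial G(v)$ projects
isomorphically onto $T_{[v]}\PP(E)$, and the curvature corresponds
to $-\LL_G/G$. It is thus nonpositive on a subspace of dimension
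$r+p-1$ at some point. This proves (2).

For (3), let $\psi$ be an exhaustion of $U_E$ with at least
$n+r-q+1$ positive Levi eigenvalues outside a compact set $C$. By
Sard's theorem, $\psi\circ\hat g$ has a regular value $b$ exceeding
the maximum of $\psi$ on $C$ and on the divisor at infinity. The
union of $\{\psi\ge b\}$ and the zero section is a compact
neighbourhood of the zero section in $E$. Apply
Proposition~\ref{prop:comparison} with $\rho=-\psi$ and $c=-b$.
At some point outside $C$, the form $\LL_\psi$ has at most $n-p+1$
positive eigenvalues. Hence $q\ge r+p$.
\end{proof}

\subsection{Plurisubharmonic seminorms}

\begin{proposition}\label{prop:seminorm}
If $W$ has a $1$-barrier, then every plurisubharmonic function
$\nu$ on $W^*$ that is a seminorm on each fibre is zero.
\end{proposition}

\begin{proof}
Suppose that $\nu\ne0$. By upper semicontinuity, $\nu(\xi)$ attains
a positive maximum over the pairs $(j,\xi)$ with $|\xi|_{h_j^*}=1$.
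Normalize this maximum to be one, and let $(j,\xi)$ attain it, with
$\xi\in W_y^*$. The Hahn--Banach theorem gives $w\in W_y$ such that
$\xi(w)=1$ and
\[
 |\zeta(w)|\le\nu(\zeta)\le|\zeta|_{h_i^*}
 \qquad\text{for all $\zeta\in W_y^*$ and all $i$}.
\]
Thus $|w|_{h_i}\le1$ for all $i$. The equality case of the
Cauchy--Schwarz inequality gives $|w|_{h_j}=1$ and
$\xi=h_j(\cdot,w)$. Hence $\KK_{h_j^*}(\xi)(u)>0$ for some $u\in T_yY$.

Take a holomorphic disc $z\mapsto\xi(z)$ in $W^*$ through $\xi$,
tangent to the $h_j^*$-horizontal lift of $u$. At $z=0$, the function
$|\xi(z)|_{h_j^*}$ has value one, zero gradient, and negative
Laplacian. Its mean over a small circle is less than one. But it
dominates the subharmonic function $\nu(\xi(z))$, which equals one
at $z=0$. This is a contradiction.
\end{proof}

\section{Stable ample bundles of rank at least the dimension}
\label{sec:steiner}

We exhibit a Griffiths-positive bundle and a stable obstructed
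bundle in one family parametrized by an open subset of an affine
space. Theorem~\ref{thm:main} follows by choosing generic parameters
near each of them.

Let $a$ be a $(k+r)\times k$ matrix of linear forms on $\PP^s$. If
$a$ is injective at every point, it defines a \emph{Steiner bundle}
$S_a$ of rank $r$ by
\begin{equation}\label{eq:steiner}
 0\longrightarrow\OO_{\PP^s}(-1)^{\oplus k}\xrightarrow{\ a\ }
 \OO_{\PP^s}^{\oplus(k+r)}\longrightarrow S_a\longrightarrow0.
\end{equation}
A smooth complement to the image of $a$ is also a complement for all
nearby matrices. It identifies the nearby Steiner bundles with one
smooth bundle, on which the Dolbeault operator depends smoothly on
the matrix.

\subsection{A positive comparison bundle}

The next lemma is a standard dimension count. Compare
\cite[\S6]{CHS} for ampleness and \cite[\S3]{DXjet} for the metric.

\begin{lemma}\label{lem:positive}
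If $r\ge s$ and $k\ge r+2s-2$, then a general matrix $a$ defines a
Griffiths-positive Steiner bundle on $\PP^s$.
\end{lemma}

\begin{proof}
Failure of injectivity at a given point has codimension $r+1>s$, so
a general $a$ is injective everywhere. For a nonzero covector $\xi$
on $\C^{k+r}$, consider the linear map $x\mapsto\xi\circ a(x)$ from
$\C^{s+1}$ to $(\C^k)^*$. Every linear map occurs as $a$ varies, and
those of rank at most $s-1$ have codimension
$2(k-s+1)>k+r-1$. Since $[\xi]$ ranges over $\PP^{k+r-1}$, for general
$a$ all these maps have kernel of dimension at most one.

Now $S_a^*=\{([x],\xi):\xi\circ a(x)=0\}$. A tangent vector to
$(S_a^*)^\circ$ with $\dot\xi=0$ satisfies $\xi\circ a(\dot x)=0$,
so $\dot x\in\C x$. Hence $([x],\xi)\mapsto\xi$ is an immersion on
$(S_a^*)^\circ$, and the Hermitian squared norm $|\xi|^2$ is strictly
plurisubharmonic there.
\end{proof}

\subsection{The Schwarzenberger bundle}

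Let $R_j$ be the space of binary forms of degree $j$. Take $s=r$,
put $d=k+r-1$, and identify $\PP^r$ with $\PP(R_r)$. Multiplication
$R_r\otimes R_{k-1}\to R_d$ gives a matrix $a_0$ that is injective
everywhere. The Schwarzenberger bundle $S_{a_0}$ has fibre
$R_d/xR_{k-1}$ at $[x]$. Consider the finite map
\[
 \pi:(\PP^1)^r=\PP(R_1)^r\longrightarrow\PP^r,\qquad
 ([\ell_1],\ldots,[\ell_r])\longmapsto[\ell_1\cdots\ell_r].
\]
Let $D_j$ be the pullback of the class of a point on the $j$th
factor, so that $\pi^*\OO(1)=\OO(D_1+\cdots+D_r)$.

\begin{proposition}\label{prop:schwarzenberger}
Let $Y$ be a projective manifold of dimension $n\ge2$, let $A$ be an
ample line bundle on $Y$, and let $t:Y\to(\PP^1)^r$ be a morphism.
For every $a$ sufficiently close to $a_0$, the bundle
$t^*\pi^*S_a\otimes A^{-1}$ has an $(n-1)$-barrier.
\end{proposition}

\begin{proof}
For $0\le j\le r$, the spaces $\ell_1\cdots\ell_jR_{d-j}\subset R_d$
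form a subbundle isomorphic to $R_{d-j}\otimes\OO(-D_1-\cdots-D_j)$.
These subbundles induce a filtration of $\pi^*S_{a_0}$ with quotients
of rank one. Comparing determinants identifies the quotients as
\[
 L_j=\OO\bigl((d-j+1)D_j-D_1-\cdots-D_{j-1}\bigr),\qquad1\le j\le r.
\]
Use Fubini--Study metrics on the factors and a positively curved
metric on $A$. The curvature of $t^*L_j\otimes A^{-1}$ is then
negative definite on $\ker dt_j$, where $t_j:Y\to\PP^1$ is the $j$th
component of $t$. This kernel has dimension at least $n-1$.
Lemma~\ref{lem:filtration} gives a barrier for $a=a_0$, and
Lemma~\ref{lem:open} gives one for nearby $a$.
\end{proof}

\subsection{Stability of its pullback}

Let $X$ be a projective manifold of dimension $n$, where
$2\le n\le r$. If $mP$ is very ample, then $r+1$ general sections
define a finite morphism $f:X\to\PP^r$ with $f^*\OO(1)=\OO_X(mP)$.
Compose $f$ with a general automorphism of $\PP^r$. Then $f(X)$ is
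not contained in the branch locus of $\pi$, and
\begin{equation}\label{eq:cover}
 Y=X\times_{\PP^r}(\PP^1)^r
\end{equation}
is smooth of dimension $n$, by Kleiman's transversality theorem
\cite{Kleiman}. It is connected by the Fulton--Hansen theorem
\cite{FH}, because $f\times\pi$ has image of dimension $n+r>r$. Write
$g:Y\to X$ and $t:Y\to(\PP^1)^r$ for the projections. The map $g$ is
finite and surjective, and the symmetric group acts on $Y$ over $X$.

\begin{proposition}\label{prop:stable}
If $d>(r-1)^3$, then $f^*S_{a_0}$ is $\mu_P$-stable.
\end{proposition}

\begin{proof}
We keep the notation $D_j$ on $Y$ and put $H=\sum_jD_j=g^*(mP)$.
Since $D_j^2=0$, symmetry gives
\[
 D_i\cdot D_j\cdot H^{n-2}=\frac{H^n}{r(r-1)}\qquad(i\ne j).
\]
Let $\mathcal F\subset f^*S_{a_0}$ have rank $l$, with $0<l<r$, and
put $D=g^*c_1(\mathcal F)$. This class is invariant, so
$D\cdot D_j\cdot H^{n-2}=D\cdot H^{n-1}/r$ for every $j$.

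Reduction modulo the forms $\ell_j$ defines a map
$g^*f^*S_{a_0}\to\bigoplus_j\OO_Y(dD_j)$. It is an isomorphism
wherever the points $[\ell_j]$ are distinct. Hence there is a set $I$
of $l$ indices such that
$g^*\mathcal F\to\bigoplus_{j\in I}\OO_Y(dD_j)$ is generically an
isomorphism. With $D_I=\sum_{j\in I}D_j$, the class $dD_I-D$ is
therefore effective. Intersecting it with the nef classes
$D_I,H,\ldots,H$ yields
\[
 \frac lr\,D\cdot H^{n-1}\le\frac{d\,l(l-1)}{r(r-1)}H^n.
\]
Consequently,
\[
 \frac{D\cdot H^{n-1}}{l\,H^n}\le\frac{d(l-1)}{l(r-1)}
 \le\frac{d(r-2)}{(r-1)^2}<\frac{d-r+1}{r}=\frac kr,
\]
where the strict inequality is equivalent to $d>(r-1)^3$. Since
$c_1(g^*f^*S_{a_0})=kH$, this says that
$\mu_P(\mathcal F)<\mu_P(f^*S_{a_0})$.
\end{proof}

\subsection{Conjugate parameters and the conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $k\ge r^3$. Lemma~\ref{lem:positive} gives a matrix $a_1$ on
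$\PP^r$, a metric $h$ on $S_{a_1}$, and $\varepsilon>0$ such that
$\KK_h\ge\varepsilon\omega_{\mathrm{FS}}$. Here
$\omega_{\mathrm{FS}}$ is the Fubini--Study curvature of $\OO(1)$.
Choose $m\ge2/\varepsilon$ with $mP$ very ample, and take $f$, $Y$,
and $g$ as in \eqref{eq:cover}. For every fibrewise injective matrix
$a$, put
\[
 E_a=f^*S_a\otimes\OO_X(-P).
\]

\textbf{Two open sets of parameters.}
Let $\omega_P>0$ be the curvature of a metric on $\OO_X(P)$. The form
$m^{-1}f^*\omega_{\mathrm{FS}}$ is the curvature of another metric on
this line bundle, and hence so is
$2m^{-1}f^*\omega_{\mathrm{FS}}-\omega_P$. Using the last metric, we
obtain a metric on $E_{a_1}$ with curvature at least
\[
 (\varepsilon-2/m)f^*\omega_{\mathrm{FS}}+\omega_P>0.
\]
Thus $E_a$ is Griffiths positive on a classical neighbourhood
$\mathcal U_+$ of $a_1$. Now apply Proposition~\ref{prop:stable}, and
Proposition~\ref{prop:schwarzenberger} with $A=g^*\OO_X(P)$. They give
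a classical neighbourhood $\mathcal U_-$ of $a_0$ on which $E_a$ is
$\mu_P$-stable and $g^*E_a$ has an $(n-1)$-barrier.

\textbf{Conjugation.}
Let $\Bbbk\subset\C$ be a finitely generated field over which $X$,
$P$, and $f$ are defined. The matrices whose coefficients are
algebraically independent over $\Bbbk$ form the complement of
countably many hypersurfaces, so they are dense. Choose such matrices
$a\in\mathcal U_-$ and $a'\in\mathcal U_+$. The $\Bbbk$-isomorphism
$\Bbbk(a)\to\Bbbk(a')$ sending $a$ to $a'$ extends to an automorphism
$\sigma$ of $\C$.

Put $E=E_a$. Then $E^\sigma\simeq E_{a'}$ is Griffiths positive,
which proves (\ref{item:galois}). Ampleness is invariant under
conjugation, so $E$ is ample. It is stable and $(n-1)$-obstructed
because $a\in\mathcal U_-$. Corollary~\ref{cor:obstruction} gives
(\ref{item:index}). Since $g$ is surjective,
Proposition~\ref{prop:seminorm} for $g^*E$ gives
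(\ref{item:singular}).

\textbf{Chern numbers.}
For $n=r=2$, sequence \eqref{eq:steiner} gives
\[
 c_1(E)=(km-2)P,\qquad
 c_2(E)=\Bigl(\frac{k(k+1)}2m^2-km+1\Bigr)P^2.
\]
The ratio $c_2(E)/c_1(E)^2$ tends to $(k+1)/(2k)$ as $m\to\infty$.
It is less than $\frac12+\eta$ if we take first $k$ and then $m$
sufficiently large.
\end{proof}

\section{Stable ample bundles of rank one less than the dimension}
\label{sec:tango}

Steiner bundles on $\PP^n$ have rank at least $n$. To reach rank
$n-1$, we use a subfamily of Tango's bundles \cite{Tango} whose
members contain a rank-two Steiner bundle along a fixed plane. The
obstruction will be supported on that plane. The main task is to
prove ampleness by bounding degrees on all other curves.

Throughout this section $n\ge10$. Fix vector spaces
$V=V'\oplus V''$ and $T_1\subset T$ with
\[
 \dim V'=3,\quad\dim V''=n-2,\quad\dim T_1=n,\quad\dim T=2n-1.
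\]
Put $\PP^n=\PP(V)$ and $\Pi=\PP(V')$. Let $B$ be the vector space of
linear maps $\beta:\Lambda^2V\to T$ with
$\beta(V'\wedge V'')\subset T_1$. For a subspace $U\subset V$, let
$c(U)$ be the codimension of $\beta(U\wedge V)$ in $T$.

\subsection{General members of the family}

\begin{lemma}\label{lem:general}
A general $\beta\in B$ has the following properties.
\begin{enumerate}
\item The induced map $\Lambda^2V'\to T/T_1$ is injective, and
$\beta(x\wedge y)\ne0$ whenever $x\wedge y\ne0$.
\item If $\dim U=2$ and $U\not\subset V'$, then $c(U)\le n-6$.
\item If $\dim U=5$, then $c(U)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part of (1) is clear. The two-dimensional subspaces of $V$
form a family of dimension $2n-2$. For such a subspace
$\langle x,y\rangle$, the equation $\beta(x\wedge y)=0$ imposes $2n-1$
conditions, unless the subspace meets both $V'$ and $V''$
nontrivially. The exceptional subspaces form a family of dimension
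$n-1$, and each imposes $n$ conditions. This proves (1).

We have $c(U)\ge c$ exactly when there is a $c$-dimensional subspace
$\Gamma\subset T^*$ such that $U$ lies in the kernel of the skew form
$\gamma\circ\beta$ for every $\gamma\in\Gamma$. Put
$s=\dim(\Gamma\cap T_1^\perp)$ and $u=c-s$. For fixed $s$, the spaces
$\Gamma$ depend on
\begin{equation}\label{eq:parameters}
 s(n-1-s)+u(2n-1-c)
\end{equation}
parameters. Extend a basis of $\Gamma\cap T_1^\perp$ to a basis of
$\Gamma$. As $\beta$ varies, the resulting $c$ forms vary
independently. The first $s$ are arbitrary elements of
$\Lambda^2V'^*\oplus\Lambda^2V''^*$, which we call \emph{split}. The
other $u$ are arbitrary elements of $\Lambda^2V^*$. The kernel of a
split form contains $U$ exactly when it contains both projections of
$U$. For skew forms on an $e$-dimensional space, having a given
$b$-dimensional subspace in the kernel imposes $b(e-b)+\binom b2$
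conditions.

\textbf{Subspaces of dimension two.}
Take $c=n-5$. Each unrestricted form imposes $2n-1$ conditions. Each
split form imposes at least $n-1$. Indeed, if $U$ projects injectively
to $V''$, it imposes at least $2n-7$. Otherwise both projections of
$U$ are nonzero, and it imposes at least $2+(n-3)$. After subtracting
\eqref{eq:parameters}, we are left with at least
\[
 s^2+uc=c^2-su\ge\tfrac34(n-5)^2>2n-2
\]
conditions, where the last inequality uses $n\ge10$. This proves (2).

\textbf{Subspaces of dimension five.}
Take $c=2$. The spaces $U$ depend on $5n-20$ parameters, and each
unrestricted form imposes $5n-10$ conditions. If $s=0$, there are
$10n-20$ conditions and only $9n-26$ parameters for $(U,\Gamma)$.

If $s=1$, then $\Gamma$ depends on $3n-5$ parameters. When the
projection of $U$ to $V''$ has dimension at least three, the split
form imposes at least $3n-12$ conditions. Otherwise $U\supset V'$,
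which lowers the number of parameters for $U$ by $3n-12$. In both
cases the conditions outnumber the parameters, since
$10+(3n-12)>3n-5$.

If $s=2$, the common kernel is a direct sum of subspaces of $V'$ and
$V''$. We may therefore assume that $U=U'\oplus U''$, with summands
of dimensions $b'\le3$ and $b''=5-b'$. The number of conditions minus
the number of parameters for $(U',U'')$ is $2b'+b''(n-3)$. This
exceeds the number $2(n-3)$ of parameters for $\Gamma$, and (3)
follows.
\end{proof}

Let $Q=(V\otimes\OO)/\OO(-1)$. If $\beta$ satisfies
Lemma~\ref{lem:general}(1), the map $x\otimes y\mapsto\beta(x\wedge y)$
gives an exact sequence of vector bundles
\begin{equation}\label{eq:tango}
 0\longrightarrow Q(-1)\longrightarrow T\otimes\OO
 \longrightarrow F_\beta\longrightarrow0.
\end{equation}
The bundle $F_\beta$ has rank $n-1$ and degree $n-1$, and $\beta$
induces a map $\Lambda^2Q\to F_\beta$.

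Write $a(\beta):V'\otimes V''\to T_1$ for the mixed component of
$\beta$. On $\Pi$, the subbundle $V''\otimes\OO(-1)$ of $Q(-1)$ maps
into $T_1\otimes\OO$. The cokernel is a rank-two Steiner bundle with
$k=n-2$. The induced map on the quotients has cokernel
$\OO(1)\oplus\OO^{\oplus(n-4)}$, because $\Lambda^2V'$ injects into
$T/T_1$ and $\Lambda^2V'/(x\wedge V')=\Lambda^2(V'/\C x)$. We obtain
\begin{equation}\label{eq:plane}
 0\longrightarrow S_{a(\beta)}\longrightarrow F_\beta|_\Pi
 \longrightarrow\OO_\Pi(1)\oplus\OO_\Pi^{\oplus(n-4)}\longrightarrow0.
\end{equation}

\subsection{Degrees on curves}

\begin{proposition}\label{prop:curves}
For general $\beta\in B$, there is a rational $\varepsilon>0$ with the
following property. Let $\phi:C\to\PP^n$ be a nonconstant map from a
smooth projective curve, and put $\delta=\deg\phi^*\OO(1)$. Then every
line subbundle $M\subset\phi^*F_\beta$ satisfies
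$\deg M\le(n-2-\varepsilon)\delta$.
\end{proposition}

\begin{proof}
\textbf{Curves in the plane.}
By Lemma~\ref{lem:positive}, $S_{a(\beta)}$ has a metric with curvature
at least $\varepsilon\omega_{\mathrm{FS}}$ for some rational
$0<\varepsilon\le1/n$. Suppose that $\phi(C)\subset\Pi$. Every quotient
line bundle of $\phi^*S_{a(\beta)}$ has degree at least
$\varepsilon\delta$, so every invertible subsheaf has degree at most
$(n-2-\varepsilon)\delta$. By \eqref{eq:plane}, either $M$ is such a
subsheaf or $\deg M\le\delta$.

\textbf{Other curves.}
Choose $z\in C$ with $\phi(z)=[x]\notin\Pi$, and put
$R=\phi^*F_\beta/M$. The bundles $R$ and $\phi^*Q$ are globally
generated, so their Harder--Narasimhan slopes are nonnegative. Let
$\mu_1\ge\cdots\ge\mu_n\ge0$ be the slopes of $\phi^*Q$, counted with
multiplicity; their sum is $\delta$. Choose a basis $e_1,\ldots,e_n$
of $V/\C x$ adapted to the filtration, with $e_i$ of slope $\mu_i$.

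In characteristic zero, tensor products of semistable bundles are
semistable \cite[Theorem~3.1.4]{HL}. Hence the image $e_{ij}\in R_z$
of $e_i\wedge e_j$ lies in the step of the Harder--Narasimhan
filtration of $R$ whose slopes are at least $\mu_i+\mu_j$. Since all
slopes of $R$ are nonnegative, it follows that
\begin{equation}\label{eq:weights}
 \deg R\ge\sum_{(i,j)\in\mathcal I}(\mu_i+\mu_j)
\end{equation}
whenever the vectors $e_{ij}$, $(i,j)\in\mathcal I$, are linearly
independent.

By Lemma~\ref{lem:general}(2), the vectors $e_{1j}$ span a subspace
of $R_z$ of some codimension $c\le n-6$. Choose a basis $e_{1j}$,
$j\in J$, of this subspace, so that $|J|=n-2-c$. By
Lemma~\ref{lem:general}(3), the vectors $e_{ij}$ with $i\le4$ span a
subspace of codimension at most one. We can therefore add at least
$c-1$ of them while keeping independence. Then \eqref{eq:weights}
gives
\[
 \deg R\ge(n-2-c)\mu_1+\sum_{j\in J}\mu_j+(c-1)\mu_4.
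\]
There are $c+2$ indices outside $J$, and their slopes have sum at
most $3\mu_1+(c-1)\mu_4$. Both estimates remain valid for $c=0$.
Combining them, we find
\[
 \deg R\ge\delta+(n-5-c)\mu_1\ge\delta+\mu_1\ge(1+1/n)\delta.
\]
Therefore $\deg M=(n-1)\delta-\deg R\le(n-2-1/n)\delta$.
\end{proof}

\subsection{Stability and the conclusion}

\begin{lemma}\label{lem:tango-stable}
Let $\beta$ satisfy Lemma~\ref{lem:general}(1), and let
$f:X\to\PP^n$ be a finite morphism from a projective $n$-dimensional
manifold. Then $f^*F_\beta$ is stable with respect to $f^*\OO(1)$.
\end{lemma}

\begin{proof}
Write $F=F_\beta$ and let $1\le j\le n-2$. By \eqref{eq:tango},
$\Lambda^jF$ has a left resolution whose $i$th term is
$(\Sym^iQ)(-i)\otimes\Lambda^{j-i}T$, for $0\le i\le j$. The sequence
\[
 0\to\Sym^{i-1}V\otimes\OO(-1)\to\Sym^iV\otimes\OO\to\Sym^iQ\to0
\]
shows that $H^i((\Sym^iQ)(-i-1))=0$ for $0\le i\le n-2$. Hence
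$H^0((\Lambda^jF)(-1))=0$, and every subsheaf of $F$ of rank $j$ has
degree at most zero. Since $F$ has slope one, it is stable.

In characteristic zero, a finite pullback of a stable bundle is
polystable \cite[Lemma~3.2.3]{HL}. It remains to show that $f^*F$ is
simple. Write $f_*\OO_X=\OO\oplus\mathcal T$. The preimage of a general
line $\ell$ is a smooth connected curve, so $H^0(\mathcal T|_\ell)=0$.
Every nonzero subsheaf of $\mathcal T$ therefore has negative slope.
The bundle $\End F$ is self-dual and semistable of slope zero, so
\[
 H^0(X,f^*\End F)=H^0(\PP^n,\End F)\oplus\Hom(\End F,\mathcal T)=\C.
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corank}]
Identify $V'$, $V''$, and $T_1$ with $R_2$, $R_{n-3}$, and $R_{n-1}$,
and let $\pi:(\PP^1)^2\to\Pi$ be the multiplication map. Fix
$\beta_1$ and $\varepsilon$ as in Proposition~\ref{prop:curves}.
Choose $m>1/\varepsilon$ with $mP$ very ample, and a finite morphism
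$f:X\to\PP^n$ with $f^*\OO(1)=\OO_X(mP)$. After a general translation
of $f$, the fibre product $Y=X\times_{\PP^n}(\PP^1)^2$ is a smooth
surface \cite{Kleiman}. Replace it by one component, and denote the
projections by $g$ and $t$. The map $g:Y\to X$ is finite. For $\beta$
satisfying Lemma~\ref{lem:general}(1), put
\[
 E_\beta=f^*\bigl(F_\beta^*(n-2)\bigr)\otimes\OO_X(-P).
\]

Proposition~\ref{prop:curves} says that the $\mathbb Q$-twisted bundle
$F_{\beta_1}^*\langle n-2-\varepsilon\rangle$ is nef. The bundle
$E_{\beta_1}$ is obtained from its pullback by twisting with the ample
class $(\varepsilon m-1)P$, so it is ample
\cite[\S6.2]{Lazarsfeld}. Hence $E_\beta$ is ample on a dense
Zariski-open subset $B^\circ\subset B$. It is $\mu_P$-stable by
Lemma~\ref{lem:tango-stable}.

Since $S_{a(\beta)}^*(n-2)\simeq S_{a(\beta)}$, the dual of
\eqref{eq:plane} gives a surjection
\[
 g^*E_\beta\longrightarrow t^*\pi^*S_{a(\beta)}\otimes g^*\OO_X(-P).
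\]
The linear map $\beta\mapsto a(\beta)$ is surjective, so we can choose
$\beta\in B^\circ$ with $a(\beta)$ arbitrarily close to $a_0$. By
Proposition~\ref{prop:schwarzenberger}, the target then has a
$1$-barrier. Thus $E_\beta$ is $1$-obstructed, and
Corollary~\ref{cor:obstruction} proves the theorem.
\end{proof}

\section{The Chern number threshold in rank two}\label{sec:threshold}

We now construct positive metrics below the threshold of
Theorem~\ref{thm:main}. The argument adapts the classical
construction of a positive metric on an extension of positive
bundles, for which see \cite{Umemura}, to a section with isolated
zeros.

\begin{proposition}\label{prop:section}
Let $E$ be an ample rank-two bundle on a smooth projective surface
$X$, and let $M$ be an ample line bundle. If $E\otimes M^{-1}$ has a
section $s$ with finite zero set $\Sigma$, then $E$ is Griffiths
positive.
\end{proposition}

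\begin{proof}
Over $X\setminus\Sigma$, the kernel of $s:E^*\to M^{-1}$ is a line
subbundle $L$. Fix a K\"ahler form $\omega$ on $X$.

\textbf{A metric on the kernel.}
By ampleness, $E^*$ has a squared Finsler metric $G$ such that
$i\partial\bar\partial\log G$ defines a K\"ahler form on $\PP(E^*)$.
This form dominates a positive multiple of the pullback of $\omega$.
Hence $G|_L$ is a Hermitian metric with curvature at most
$-\varepsilon\omega$, for some $\varepsilon>0$. For any smooth metric
on $E\otimes M^{-1}$, the form $i\partial\bar\partial\log|s|^2$ is
bounded below on $X\setminus\Sigma$ by a multiple of $\omega$. For
small $\delta>0$, the metric $k_1=|s|^{2\delta}G|_L$ is therefore
negatively curved.

Let $U$ be a union of small disjoint coordinate balls centred at the
points of $\Sigma$. Choose a Griffiths-negative Hermitian metric $h_U$
on $E^*$ near $\overline U$, scaled so that $h_U|_L<k_1$ on
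$\partial U$. The opposite inequality holds near $\Sigma$, where
$k_1/h_U|_L$ tends to zero. Take a regularized maximum of the
logarithms of these two metrics on $U\setminus\Sigma$
\cite[Chapter~I, Lemma~5.18]{Demailly}, and use $k_1$ outside $U$.
This gives a smooth negatively curved metric $k$ on $L$ that equals
$h_U|_L$ near $\Sigma$.

Extend $h_U$ from a neighbourhood of $\Sigma$ to a smooth Hermitian
metric $h'$ on $E^*$. The positive function $k/h'|_L$ equals one near
$\Sigma$, so it is smooth on $X$. Multiplying $h'$ by it gives a
Hermitian squared norm $\Phi_0$ on $E^*$. It restricts to $k$ on $L$,
and it is Griffiths negative near $\Sigma$.

\textbf{Adding the section.}
Give $M^{-1}$ a negatively curved metric, and put
$\Phi_1(\xi)=|\xi(s)|^2$. This function is plurisubharmonic on $E^*$.
We claim that, at each $\xi\ne0$, the form $\LL_{\Phi_0}$ is positive
definite on the null space of $\LL_{\Phi_1}$. Over $\Sigma$ this is
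clear. If $\xi(s)\ne0$, the null space consists of vertical vectors,
on which $\LL_{\Phi_0}$ is positive. If $\xi\in L$, the null space is
the tangent space of the total space of $L$, and the claim follows
from the negativity of $k$.

By compactness of the unit sphere bundle and homogeneity,
$\Phi_0+C\Phi_1$ is strictly plurisubharmonic on $(E^*)^\circ$ for
large $C$. It is a Hermitian squared norm, and its dual metric is
Griffiths positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Put $A=\OO(1)$ on $\PP^2$ and $A=\OO(1,1)$ on $\PP^1\times\PP^1$.
The Riemann--Roch theorem gives
\[
 2\chi(E\otimes A^{-1})=
 \begin{cases}
 c_1(E)^2-2c_2(E)+\deg E&\text{on }\PP^2,\\
 c_1(E)^2-2c_2(E)&\text{on }\PP^1\times\PP^1.
 \end{cases}
\]
This is positive in both cases. The bundle $E^*\otimes A\otimes K_X$
has ample dual, so Serre duality gives $H^2(E\otimes A^{-1})=0$.
Hence $E\otimes A^{-1}$ has a nonzero section. Let $D$ be the
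divisorial part of its zero scheme. Effective divisors on these two
surfaces are nef, so $M=A(D)$ is ample. The induced section of
$E\otimes M^{-1}$ has finitely many zeros, and
Proposition~\ref{prop:section} applies.
\end{proof}

\section{Two problems on partial positivity}\label{sec:applications}

Both applications use the count of directions in
Corollary~\ref{cor:obstruction}. The bundles of
Theorem~\ref{thm:main} were shown in its proof to be
$(n-1)$-obstructed.

\begin{proof}[Proof of Theorem~\ref{thm:applications}]
\textbf{The convexity index.}
Take $E$ as in Theorem~\ref{thm:main}, and embed $X$ as
$\PP(\OO_X)$ in $Z=\PP(\OO_X\oplus E)$. The normal bundle is $E$,
and the complement is $U_E$. By Corollary~\ref{cor:obstruction}(3),
$U_E$ is not $(n+r-2)$-convex. On the other hand, Liu--Wan
\cite[Proposition~5.4]{LW} show that $U_E$ is $(n+r-1)$-convex
whenever $E$ is a stable bundle of rank $r$ and positive degree on a
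compact K\"ahler $n$-fold. This proves (\ref{item:HS}).

\textbf{The Andreotti--Grauert converse.}
Put $r=q+1$, $n=N-q$, and $s=\min(n,r)\ge2$. Let $E_1$ be a bundle of
rank $r$ on $\PP^s$ given by Theorem~\ref{thm:main}. Put
$X=\PP^s\times\PP^{n-s}$ and $E=E_1\boxtimes\OO(1)$. This bundle is
ample, and restriction to a copy of $\PP^s$ shows that it is
$(s-1)$-obstructed. The variety $\PP(E)$ is rational of dimension
$N$. By Corollary~\ref{cor:obstruction}(2), the line bundle
$L=\OO_{\PP(E)}(-1)$ can be $q'$-positive only if
\[
 q'\ge r+s-2=\min(2q,N-1).
\]

It remains to check that $L$ is $q$-ample. Let $\varpi:\PP(E)\to X$
be the projection, let $A$ be a line bundle on $X$, and let
$b\in\mathbb Z$. For large $m$, the Leray spectral sequence gives
\[
 H^i\bigl(\PP(E),L^{m+b}\otimes\varpi^*A\bigr)\simeq
 H^{i-r+1}\bigl(X,\Sym^{m+b-r}E\otimes\det E\otimes A\bigr).
\]
Since $E$ is ample, this vanishes for $i>r-1=q$ and $m\gg0$. Every
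coherent sheaf on $\PP(E)$ has a left resolution by finite sums of
line bundles $L^b\otimes\varpi^*A$. Only finitely many terms of the
resolution affect cohomology in degrees at most $N$, so the same
vanishing holds for that sheaf. This proves (\ref{item:AG}).
\end{proof}

\end{document}
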